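\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Exc}{Exc}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\WW}{\mathcal W}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}

\title[The cone conjecture in families]{The movable cone conjecture in families\\ of Calabi--Yau varieties}
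\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Morrison's movable cone conjecture is invariant under deformation of Calabi--Yau manifolds of any dimension. This was known in dimension three. The fibers may also have \(\QQ\)-factorial terminal singularities. We further prove that the strong form of the conjecture passes through extremal transitions, from a crepant resolution of a degenerate fiber to the very general fiber.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{Calabi--Yau variety} in this paper is a normal complex projective variety \(X\) with canonical singularities such that \(\omega_X\simeq\OO_X\) and \(H^1(X,\OO_X)=H^2(X,\OO_X)=0\). We call it \emph{minimal} if it is \(\QQ\)-factorial and terminal, and a \emph{Calabi--Yau manifold} if it is smooth. Write \(\Nef(X)\) and \(\Mov(X)\) for the closed nef and movable cones, and \(\Nef^+(X)\) and \(\Mov^+(X)\) for the convex hulls of their rational points.

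The \emph{movable cone conjecture} predicts, for minimal \(X\), that the action of \(\Bir(X)\) on \(\Mov^+(X)\) has a rational polyhedral fundamental domain. The \emph{nef cone conjecture} predicts the same for the action of \(\Aut(X)\) on \(\Nef^+(X)\) \cite{Mor93,Mor96,Kaw97}. The movable cone and the birational automorphism group can both jump in a smooth family. Many known cases of the conjecture therefore concern only the general member of a family \cite{CO,Yanez}.

\begin{quest}\label{quest}
If the movable cone conjecture holds for a Calabi--Yau manifold \(X\), does it hold for every Calabi--Yau manifold deformation equivalent to \(X\)?
\end{quest}

Lutz \cite[Theorem~1.1]{Lutz} answered this affirmatively for threefolds, and proved the same for the nef cone conjecture. His proof measures the jump by a Weyl group. It rests on Wilson's classification of contractions of threefolds \cite{Wilson} and on the smoothness of threefold flops, neither of which is available in higher dimension. Choi, Li, Li and Zhou \cite{CLLZ} obtained generic invariance of cones in families, which does not reach the special fibers. To our knowledge the question has been open in every dimension \(n\ge4\). We answer it in all dimensions.

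\begin{theorem}[cf. Theorem \ref{thm:global}]\label{thm:A}
Let \(\pi:\XX\to B\) be a family over a connected base, of one of the following kinds.
\begin{enumerate}
\item A proper holomorphic submersion whose fibers are Calabi--Yau manifolds.
\item A flat projective morphism of schemes of finite type over \(\CC\) whose closed fibers are minimal Calabi--Yau varieties.
\end{enumerate}
If the movable cone conjecture holds for one fiber, then it holds for every fiber.
\end{theorem}

The method also applies when the central fiber has canonical singularities, so that its resolution may have larger Picard number than the nearby fibers. We say that a minimal Calabi--Yau variety satisfies the \emph{strong cone conjecture} if the minimal Calabi--Yau varieties birational to it form finitely many isomorphism classes and each satisfies the nef cone conjecture. This implies the movable cone conjecture (Lemma~\ref{lem:strong}). The converse holds for Kawamata's effective versions of these statements if good minimal models exist \cite[Theorem~1.4]{GLSW}.

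\begin{theorem}[cf. Theorem \ref{thm:transition}]\label{thm:B}
Let \(\pi:\XX\to C\) be a flat projective family of Calabi--Yau varieties over a smooth curve, with minimal very general fiber. If a \(\QQ\)-factorial terminalization of one fiber satisfies the strong cone conjecture, then so does the very general fiber.
\end{theorem}

Theorem~\ref{thm:B} appears to be new even for conifold transitions of threefolds. The two theorems have the following unconditional consequences.

\begin{corollary}[cf. Section \ref{sec:examples}]\label{cor:examples}
The movable cone conjecture holds for
\begin{enumerate}
\item every smooth hypersurface of multidegree \((2,\dots,2)\) in \((\PP^1)^{n+1}\), for \(n\ge3\);
\item every smooth anticanonical hypersurface in a product of two del Pezzo surfaces of degree at least two.
\end{enumerate}
\end{corollary}

Part~(1) is due to Cantat and Oguiso \cite{CO} for a general hypersurface, and to Lutz for \(n=3\). Like Lutz, we work with the cones \(\Mov^+\) and \(\Nef^+\), and we make no claim that their boundary classes are effective. We also do not prove that the nef cone conjecture for a single fiber is deformation invariant when \(n\ge4\).

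The main idea comes from Li's proof that smooth limits of Calabi--Yau threefolds are projective \cite{Li}. Li runs a minimal model program on the total space, directed by a polarization of the punctured fibers, and shows that its steps leave the central fiber unchanged \cite[Lemma~5.2]{Li}. He also extends the flops of the central fiber to the family \cite[Proposition~3.3]{Li}. In higher dimension the central fiber can change, as the Mukai flops in \cite[\S8]{Li} show. A count of Picard numbers proves that it is still unchanged in codimension one (Lemma~\ref{lem:rank}). Each small model \(\YY\) of the total space therefore gives a linear isomorphism \(w_\YY\) from the N\'eron--Severi space of the generic fiber to that of the central fiber. These maps take the place of the Weyl group, and no classification of contractions is needed.

To pass from the generic fiber to the central one, we pair \(w_\YY(x)\) with a fixed complete intersection curve. In dimension three this degree is used in \cite[Lemma~4.3]{Li} to terminate a sequence of reflections. We show that it is smallest when \(x\) is nef on \(\YY\) (Lemma~\ref{lem:degree}). By integrality, only finitely many of the maps \(w_\YY\) are then needed on a rational polyhedral cone. In the other direction we do not lift birational automorphisms. We show instead that the models with a prescribed central fiber give finitely many markings up to birational automorphisms of the generic fiber (Proposition~\ref{prop:markings}). This uses a finiteness theorem of Serebrennikov, and it also proves Theorem~\ref{thm:B}.

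\section{Preliminaries}\label{sec:prelim}

\subsection{Small modifications}
Write \(N^1(X)\) for the real N\'eron--Severi space and \(\rho(X)\) for its dimension. The interior of \(\Mov(X)\) is denoted by \(\Mov^\circ(X)\). On a Calabi--Yau variety, numerical and \(\QQ\)-linear equivalence of \(\QQ\)-Cartier divisors coincide, because \(H^1(X,\OO_X)=0\). Canonical singularities are rational, so the groups \(H^i(X,\OO_X)\) are birational invariants of such varieties.

Every Calabi--Yau variety \(Z\) has a \(\QQ\)-factorial terminalization \(\widehat Z\to Z\), and \(\widehat Z\) is a minimal Calabi--Yau variety \cite[Corollary~1.4.3]{BCHM}. A birational map between minimal Calabi--Yau varieties is an isomorphism in codimension one and a composite of flops \cite{Kaw08}. We call it a \emph{small modification}. Strict transform along it identifies the spaces \(N^1\), the lattices of Weil divisor classes and the movable cones.

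We use two standard facts. First, if a class is nef on \(X'\) and ample on a small modification \(X''\), then \(X'\dashrightarrow X''\) is an isomorphism. Indeed, the negativity lemma makes this map a morphism, and a small morphism onto a \(\QQ\)-factorial variety is an isomorphism. Second, by \cite[Corollary~1.1.5]{BCHM},
\begin{equation}\label{eq:chambers}
 \Mov^\circ(X)\subset\bigcup_{X\dashrightarrow X'}\Nef^+(X')\subset\Mov^+(X),
\end{equation}
where the union runs over all small modifications. We recall the argument, in relative form, in Lemma~\ref{lem:cover}.

\subsection{Fundamental domains}
\begin{lemma}[{Looijenga \cite[4.1, 4.14, 4.15]{Looijenga}}]\label{lem:looijenga}
Let \(\mathcal C\) be a closed strictly convex cone with nonempty interior, and let \(\Gamma\) be a group of linear maps preserving \(\mathcal C\) and a lattice. Suppose that the \(\Gamma\)-translates of a rational polyhedral cone \(\Pi\subset\mathcal C\) cover the interior of \(\mathcal C\). Then \(\Gamma\cdot\Pi=\mathcal C^+\), and the action on \(\mathcal C^+\) has a rational polyhedral fundamental domain.
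\end{lemma}

Finitely many cones may be used in place of \(\Pi\), since one can take their sum. The next lemma is close to the results of \cite{GLSW}, but does not assume the existence of good minimal models.

\begin{lemma}\label{lem:strong}
Let \(X\) be a minimal Calabi--Yau variety.
\begin{enumerate}
\item The strong cone conjecture holds for \(X\) if and only if \(\Mov^\circ(X)\) is covered by the \(\Bir(X)\)-translates of finitely many rational polyhedral cones, each contained in the nef cone of a small modification. In this case the movable cone conjecture holds for \(X\).
\item If the strong cone conjecture holds for \(X\), then the Calabi--Yau varieties birational to \(X\), minimal or not, form finitely many isomorphism classes. Each satisfies the nef cone conjecture.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume the strong cone conjecture. Let \(X_1,\dots,X_k\) represent the isomorphism classes of small modifications, with fundamental domains \(\Pi_i\subset\Nef(X_i)\). An isomorphism between two small modifications defines an element of \(\Bir(X)\). By \eqref{eq:chambers}, the translates of the \(\Pi_i\) therefore cover \(\Mov^\circ(X)\). Lemma~\ref{lem:looijenga} gives the movable cone conjecture.

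Conversely, let \(P_j\subset\Nef(X_j)\) be cones as in~(1), and let \(X'\) be any small modification. An ample class on \(X'\) lies in a translate of some \(P_j\). The corresponding birational map \(X_j\dashrightarrow X'\) takes a nef class to an ample class, so it is an isomorphism. Thus \(X'\) is isomorphic to one of the \(X_j\), and its ample cone is covered by the images of the \(P_j\) under isomorphisms \(X_j\simeq X'\). For fixed \(j\), two such isomorphisms differ by an element of \(\Aut(X')\). Lemma~\ref{lem:looijenga} completes the proof of~(1).

For~(2), let \(g:\widehat Z\to Z\) be a \(\QQ\)-factorial terminalization of a Calabi--Yau variety birational to \(X\), and let \(a\in N^1(Z)\) be ample. Under a suitable isomorphism \(\widehat Z\simeq X_i\), the class \(g^*a\) lies in the relative interior of a face \(\sigma\) of \(\Pi_i\). All classes in \(\sigma\) are nef. Hence the curves contracted by \(g\) are exactly those on which \(\sigma\) vanishes identically. It follows that \(Z\) is isomorphic to a variety \(Z_\sigma\) determined by \(\sigma\). By the relative basepoint-free theorem, \(\sigma\) is the pullback of a rational polyhedral cone in \(\Nef(Z_\sigma)\).

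There are only finitely many faces \(\sigma\). So there are finitely many \(Z\), and the ample cone of each is covered by the images of these cones under isomorphisms \(Z_\sigma\simeq Z\). We conclude as before.
\end{proof}

\subsection{Polarizations of bounded degree}
The following statement belongs to Serebrennikov's finiteness results \cite{Ser1,Ser2}; see \cite{Szendroi} for threefolds. We include a proof of the form we need. Its last step is the classical argument that constant periods force isotriviality.

\begin{proposition}\label{prop:finite}
Let \(X\) be a Calabi--Yau variety of dimension \(n\), and let \(d>0\). Up to isomorphism there are finitely many pairs \((Z,a)\) in which \(Z\) is a Calabi--Yau variety birational to \(X\) and \(a\in N^1(Z)\) is the class of an ample Cartier divisor with \(a^n\le d\).
\end{proposition}

\begin{proof}
\smallskip\noindent\emph{Step 1. A bounded family.}
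There is an \(m\), depending only on \(n\), such that \(ma\) is very ample \cite[Theorem~1.1 and Lemma~1.2]{KollarEff}. The embedded varieties have bounded degree, so they occur in a polarized flat family of finite type. By noetherian induction it suffices to prove the following. Let \(\mathcal Z\to S\) be a polarized flat projective family over an irreducible variety, in which our pairs occur over a dense set \(\Sigma\subset S\). Then the polarized fibers over some nonempty open subset are all isomorphic.

Gorenstein rational singularities form an open condition \cite{Elkik}. So does the vanishing of \(H^1(\OO)\) and \(H^2(\OO)\), and in its presence so does triviality of the canonical bundle. After shrinking \(S\), we may therefore assume that \(S\) is smooth and all fibers are Calabi--Yau varieties. We may also assume that there is a smooth projective family \(h:\WW\to S\) resolving \(\mathcal Z\) fiber by fiber. Let \(\mathbb V\) be the primitive part of \(R^nh_*\ZZ\) modulo torsion.

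\smallskip\noindent\emph{Step 2. The periods are constant.}
For a resolution \(W\) of \(X\), let \(T\) be the smallest saturated Hodge substructure of \(H^n(W,\ZZ)/\text{torsion}\) whose complexification contains \(H^{n,0}\). Pullback by a birational morphism is a split injection that preserves the cup product and \(H^{n,0}\). Thus \(T\), with its cup product, is a birational invariant. Cup product with any divisor class kills \(H^{n,0}\), hence kills \(T\).

For \(s\in\Sigma\) we obtain an isometric embedding of Hodge structures \(\varphi_s:T\to\mathbb V_s\). It is an integral Hodge class in \(T^\vee\otimes\mathbb V_s\), and its norm does not depend on \(s\). By \cite[Theorem~1.1]{CDK}, the integral Hodge classes of bounded norm in the fibers of \(T^\vee\otimes\mathbb V\) form an algebraic variety finite over \(S\). In it, take a component of the closure of the points \(\varphi_s\) that dominates \(S\), and let \(S'\) be its smooth locus. The tautological section over \(S'\) is flat and is everywhere a morphism of Hodge structures. It is injective at some point, hence at all points. The image of a generator of \(T^{n,0}\) is then a nonzero flat section that is everywhere of type \((n,0)\).

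\smallskip\noindent\emph{Step 3. The family is locally trivial.}
Any two points of \(S'\) lie on the image of a smooth connected curve, so we may pull back the families to such a curve \(B\). Apply the global invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{Deligne} and take components of type \((n,0)\). The flat section is then induced by a holomorphic \(n\)-form \(\Omega\) on a smooth compactification of \(\WW_B\). This form descends to the smooth locus \(U\) of \(\mathcal Z_B\to B\). On each fiber it gives a nonzero section of the trivial canonical sheaf, so it has no zeros there.

For a local coordinate \(t\) on \(B\), define a vector field \(\theta\) on \(U\) by \(\iota_\theta(dt\wedge\Omega)=\Omega\). Then \(\theta(t)=1\). Since \(\mathcal Z_B\) is normal and the complement of \(U\) has codimension at least two, \(\theta\) extends to a derivation on \(\mathcal Z_B\). Its flow \cite{Kaup} trivializes the proper family locally on \(B\) and preserves the Chern class of the polarization. All polarized fibers over \(S'\) are thus isomorphic, and the image of \(S'\) contains an open subset of \(S\).
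\end{proof}

\section{The family and its small models}\label{sec:models}

Throughout this section \(\pi:\XX\to C\) is a flat projective family of \(n\)-dimensional Calabi--Yau varieties over a smooth curve, and \(0\in C\) is a closed point. Fix an algebraic closure \(\overline K\) of \(K=\CC(C)\), and let \(X=\XX_{\overline K}\) be the geometric generic fiber. A very general closed fiber is obtained from \(X\) by an isomorphism of fields \(\overline K\simeq\CC\) \cite[Lemma~2.1]{Vial}. Section~\ref{sec:prelim} therefore applies to \(X\), and each cone conjecture holds for \(X\) if and only if it holds for the very general fiber. We assume that \(X\) is minimal, and put \(V=N^1(X)\).

Fix an extension to \(\overline K\) of the valuation of \(K\) at \(0\). Each finite extension of \(K\) in \(\overline K\) then defines a pointed smooth curve over \((C,0)\). A \emph{base change} means passing to a neighborhood of the marked point on such a curve, which we again call \((C,0)\). Base changes do not affect \(X\) or \(X_0\), and any two are dominated by a third. We make a first base change so that \(K_\XX\sim0\) and \(V\) is spanned by divisors defined over the function field of \(C\).

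By inversion of adjunction, \((\XX,X_t)\) is plt for every \(t\) \cite[Theorem~5.50]{KM}. Since \(X_t\) is Cartier, exceptional divisors centered in a fiber have positive discrepancy over \(\XX\). The remaining exceptional divisors have positive discrepancy because \(X\) is terminal. Thus \(\XX\) is terminal, also after base change. Every \(\gamma\in\Bir(X)\) is defined over some base change, where it gives a self-map of \(\XX\) that is an isomorphism in codimension one \cite[Corollary~3.54]{KM}. In particular it induces an element \(\gamma_0\in\Bir(X_0)\).

A \emph{model} is a normal \(\QQ\)-factorial variety \(\YY\), projective over a base change \(C\), together with a birational map \(\XX\dashrightarrow\YY\) over \(C\) that is an isomorphism in codimension one. A small \(\QQ\)-factorialization of \(\XX\) is an example. We write \(Y\) for the geometric generic fiber of \(\YY\); it is a small modification of \(X\). The closed fibers of \(\YY\) are irreducible. Hence \(V\) is the space of real divisors on \(\YY\) modulo real linear equivalence over \(C\), and restriction defines a linear map
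\[
 r_\YY:V\longrightarrow N^1(Y_0).
\]

\begin{lemma}\label{lem:model}
Let \(\YY\) be a model.
\begin{enumerate}
\item The central fiber \(Y_0\) is a Calabi--Yau variety, and the induced map \(X_0\dashrightarrow Y_0\) is birational. Every base change of \(\YY\) is a model with the same map \(r_\YY\).
\item The map \(r_\YY\) is an isomorphism. Its inverse takes the class of an ample Cartier divisor on \(Y_0\) to the class of an ample Cartier divisor on \(Y\) with the same top self-intersection.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor \(Y_t\) is the strict transform of \(X_t\), and \(K_\YY\sim0\). The pairs \((\XX,X_t)\) and \((\YY,Y_t)\) have the same exceptional divisors and the same discrepancies, so the second is plt. Thus \(\YY\) is Cohen--Macaulay, and the scheme \(Y_t\) is reduced and normal \cite[Proposition~5.51]{KM}. By adjunction it is klt with trivial canonical bundle, hence canonical. It is birational to \(X_t\), which gives the vanishing of \(H^1(\OO)\) and \(H^2(\OO)\).

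A base change of \(\YY\) is normal because its fibers are. Every divisor on it is \(\QQ\)-linearly equivalent to a pullback from \(\YY\) plus a combination of fibers. So it is \(\QQ\)-factorial, which proves~(1).

The vanishing of \(H^1(\OO)\) and \(H^2(\OO)\) makes the relative Picard scheme of \(\YY\) \'etale over \(C\) \cite[\S9.5]{Kleiman}. Every line bundle on \(Y_0\) therefore extends to \(\YY\) after a base change, and \(r_\YY\) is surjective. Suppose that \(r_\YY(x)=0\), and let \(H\) be relatively ample. Then \(x\cdot H^{n-1}=x^2\cdot H^{n-2}=0\) on \(Y_0\), hence on \(Y\). The Hodge index theorem gives \(x=0\). The last assertion follows from openness of ampleness and constancy of intersection numbers.
\end{proof}

Put \(N_\YY=r_\YY^{-1}(\Nef(Y_0))\) and \(N_\YY^+=r_\YY^{-1}(\Nef^+(Y_0))\). By Lemma~\ref{lem:model},
\begin{equation}\label{eq:nefinclusion}
 N_\YY\subset\Nef(Y)\subset\Mov(X).
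\end{equation}

\begin{lemma}\label{lem:cover}
Every \(x\in\Mov^\circ(X)\) belongs to \(N_\YY^+\) for some model \(\YY\).
\end{lemma}

\begin{proof}
Choose finitely many rational classes in \(\Mov^\circ(X)\) whose convex hull contains \(x\) in its interior. They are big over \(C\). On a fixed model, a small positive multiple of each is represented by a klt boundary, and these boundaries can be given a common ample summand. The canonical class is trivial. So \cite[Theorem~1.2 and Corollary~1.1.5]{BCHM} gives a \(\QQ\)-factorial log terminal model \(\YY\) over \(C\) for the boundary representing a multiple of \(x\). It also gives a rational polytope containing \(x\) whose classes are all nef on \(\YY\) over \(C\).

A divisor contracted by the map to \(\YY\) lies in the relative stable base locus of \(x\). This locus contains no horizontal divisor because \(x\in\Mov^\circ(X)\). It contains no vertical divisor because the fibers are irreducible. Thus \(\YY\) is a model, and \(x\in N_\YY^+\).
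\end{proof}

For a Calabi--Yau variety \(Z\), let \(\UU(Z)\) be the set of all isomorphisms
\[
 u=r_\YY^{-1}\circ\iota^*:N^1(Z)\longrightarrow V,
\]
where \(\YY\) is a model and \(\iota:Y_0\to Z\) is an isomorphism.

\begin{proposition}\label{prop:markings}
There are finitely many \(u_1,\dots,u_k\in\UU(Z)\) such that every element of \(\UU(Z)\) has the form \(\gamma_*\circ u_j\) with \(\gamma\in\Bir(X)\).
\end{proposition}

\begin{proof}
Choose ample Cartier classes \(a_1,\dots,a_r\) spanning \(N^1(Z)\), and put \(a=\sum a_i\). Let \(u\in\UU(Z)\) come from a model \(\YY\). By Lemma~\ref{lem:model}, the \(u(a_i)\) are ample Cartier classes on \(Y\), and \(u(a)^n=a^n\). By Proposition~\ref{prop:finite}, the pairs \((Y,u(a))\) form finitely many isomorphism classes.

For a fixed pair, the classes \(b\) such that \(b\) and \(u(a)-b\) are both nef form a compact set. It contains only finitely many Cartier classes, among them the \(u(a_i)\). Hence the tuples \((Y,u(a_1),\dots,u(a_r))\) also form finitely many isomorphism classes. An isomorphism between the tuples of \(u\) and \(u'\) defines \(\gamma\in\Bir(X)\) with \(\gamma_*u(a_i)=u'(a_i)\) for all \(i\). Then \(u'=\gamma_*\circ u\).
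\end{proof}

\section{Specialization of a movable class}\label{sec:specialization}

We keep the notation of Section~\ref{sec:models}, and assume in this section that \(X_0\) is also minimal.

\subsection{The central fiber of a model}

\begin{lemma}\label{lem:rank}
After shrinking \(C\), the family \(\XX\) is itself a model. For every model \(\YY\), the central fiber \(Y_0\) is minimal. In particular \(X_0\dashrightarrow Y_0\) is a small modification.
\end{lemma}

\begin{proof}
Let \(\XX'\to\XX\) be a small \(\QQ\)-factorialization. By Lemma~\ref{lem:model}, the morphism \(X'_0\to X_0\) is birational and crepant. It is small because \(X_0\) is terminal, and then an isomorphism because \(X_0\) is \(\QQ\)-factorial. So \(\XX'\to\XX\) is finite near the central fiber, hence an isomorphism there. Lemma~\ref{lem:model} now gives \(\rho(X_0)=\dim V\).

For any model \(\YY\), a \(\QQ\)-factorial terminalization \(\widehat Y_0\) of \(Y_0\) is a small modification of \(X_0\). Therefore
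\[
 \rho(\widehat Y_0)=\rho(X_0)=\dim V=\rho(Y_0).
\]
An ample class on \(\widehat Y_0\) is then a pullback from \(Y_0\), and \(\widehat Y_0\to Y_0\) is an isomorphism.
\end{proof}

We identify \(V\) with \(N^1(X_0)\) by \(r_\XX\). For a model \(\YY\), let
\[
 w_\YY:V\xrightarrow{\ r_\YY\ }N^1(Y_0)\longrightarrow N^1(X_0)
\]
be restriction followed by strict transform. This is a rational linear isomorphism with \(w_\YY(N_\YY)\subset\Mov(X_0)\). It need not be the identity, since \(\XX\dashrightarrow\YY\) may be undefined along a divisor of \(X_0\).

The next lemma extends flops of the central fiber to the family. Results of this kind go back to Koll\'ar and Mori \cite[Theorem~11.10]{KMflips}; see also \cite{dFH} and \cite[Proposition~3.3]{Li}.

\begin{lemma}\label{lem:lift}
Let \(\YY\) be a model and \(\beta:Y_0\dashrightarrow Z\) a small modification. There are a model \(\YY'\) and an identification \(Y'_0\simeq Z\) under which \(\YY\dashrightarrow\YY'\) induces \(\beta\) and \(r_{\YY'}=\beta_*\circ r_\YY\). Consequently
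\begin{equation}\label{eq:movinclusion}
 r_\YY^{-1}(\Mov(Y_0))\subset\Mov(X).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that \(\beta\) is a single flop, with small contractions \(f:Y_0\to T\) and \(f^+:Z\to T\). Let \(L\) be the pullback to \(Y_0\) of a very ample divisor on \(T\). Let \(D\) be a Cartier divisor on \(Y_0\) whose strict transform on \(Z\) is ample. After a base change they extend to Cartier divisors \(\mathcal L\) and \(\mathcal D\) on \(\YY\).

Kawamata--Viehweg vanishing gives \(H^1(Y_0,L)=0\). So the sections of \(L\) extend, and \(\mathcal L\) is relatively generated after shrinking \(C\). Let \(F:\YY\to\TT\) be the associated contraction over \(C\). Its fibers in \(Y_0\) are the fibers of \(f\). By Zariski's main theorem, \(F\) is birational and is an isomorphism near every point of \(Y_0\setminus\Exc(f)\). A horizontal exceptional divisor would meet \(Y_0\) in a divisor contained in \(\Exc(f)\), which is impossible. Thus \(F\) is small after shrinking \(C\).

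Take a klt boundary \(\Delta\) on \(\YY\) that is \(\QQ\)-linearly equivalent over \(\TT\) to a positive multiple of \(\mathcal D\). By \cite[Theorem~1.2]{BCHM}, the pair \((\YY,\Delta)\) has a \(\QQ\)-factorial log terminal model \(\YY'\) over \(\TT\). The map \(\YY\dashrightarrow\YY'\) is an isomorphism outside \(\Exc(F)\), and \(\YY'\) is a model. By Lemma~\ref{lem:rank}, the induced map \(Y_0\dashrightarrow Y'_0\) is a small modification. The total spaces are isomorphic at the generic point of every prime divisor of \(Y_0\). Restriction to the central fiber therefore commutes with strict transform.

The transform of \(\mathcal D\) on \(\YY'\) is semiample over \(\TT\) by the basepoint-free theorem. So the transform of \(\mathcal D+k\mathcal L\) is nef over \(C\) for \(k\gg0\). Its restriction to \(Y'_0\) is the strict transform of \(D+kL\), and this class is ample on \(Z\). Hence \(Y'_0\dashrightarrow Z\) is an isomorphism.

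Finally, \eqref{eq:nefinclusion} for \(\YY'\) shows that \(r_\YY^{-1}(\beta^*\Nef(Z))\subset\Mov(X)\). Let \(\beta\) vary, apply \eqref{eq:chambers} to \(Y_0\), and take closures to obtain \eqref{eq:movinclusion}.
\end{proof}

\subsection{The degree of a specialization}
Fix a very ample divisor \(H\) on \(X_0\). For each model define a linear form on \(V\) by
\[
 \lambda_\YY(x)=w_\YY(x)\cdot H^{n-1}.
\]

\begin{lemma}\label{lem:degree}
Let \(\YY\) and \(\YY'\) be models.
\begin{enumerate}
\item If \(x\in N_\YY\), then \(\lambda_\YY(x)\le\lambda_{\YY'}(x)\). If equality holds, then \(w_\YY(x)=w_{\YY'}(x)\).
\item If \(x\in\Mov(X)\) is the class of a Cartier divisor on \(\XX\), then \(\lambda_\YY(x)\) is a nonnegative integer.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero pseudoeffective class on \(X_0\) has positive degree against \(H^{n-1}\). For~(1) it thus suffices to show that \(w_{\YY'}(x)-w_\YY(x)\) is pseudoeffective. By continuity we may assume that \(x\) is the class of a \(\QQ\)-divisor \(D\) on \(\YY\) that is ample over \(C\). Let \(D'\) be its strict transform on \(\YY'\).

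Over a common base change, choose a resolution \(\WW\) dominating \(\XX\), \(\YY\) and \(\YY'\), on which the strict transform \(W_0\) of \(X_0\) is smooth. Write \(p:\WW\to\YY\) and \(p':\WW\to\YY'\). Then
\[
 p'^*D'=p^*D+G,
\]
where \(G\) is \(p'\)-exceptional and \(-G\) is \(p'\)-nef. The negativity lemma gives \(G\ge0\). Since \(W_0\) is not exceptional, \(G|_{W_0}\) is effective. Restrict the equality to \(W_0\) and push it forward to \(X_0\). By Lemma~\ref{lem:rank}, the two pullbacks become \(w_{\YY'}(x)\) and \(w_\YY(x)\). Their difference is effective, which proves~(1).

Now let \(x\in\Mov^\circ(X)\), and choose a model \(\YY_1\) with \(x\in N_{\YY_1}\) by Lemma~\ref{lem:cover}. Then \(\lambda_\YY(x)\ge\lambda_{\YY_1}(x)\ge0\). By continuity \(\lambda_\YY\) is nonnegative on \(\Mov(X)\).

The strict transform on \(\YY\) of a Cartier divisor on \(\XX\) is an integral Weil divisor. As \(Y_0\) is a normal Cartier divisor, \(\YY\) is smooth at the codimension-one points of \(Y_0\). The restriction to \(Y_0\) is therefore the class of an integral Weil divisor, and so is its strict transform on \(X_0\). Its degree against \(H^{n-1}\) is an integer.
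\end{proof}

\begin{theorem}\label{thm:down}
If \(X\) satisfies the movable cone conjecture, then so does \(X_0\).
\end{theorem}

\begin{proof}
Let \(\Pi\subset\Mov(X)\) be a rational polyhedral fundamental domain. Choose generators \(x_1,\dots,x_k\) of \(\Pi\) that are classes of Cartier divisors on \(\XX\).

\smallskip\noindent\emph{Step 1. Finitely many models suffice.}
By Lemma~\ref{lem:degree}(2), the vectors \((\lambda_\YY(x_1),\dots,\lambda_\YY(x_k))\) lie in \(\ZZ_{\ge0}^k\). By Dickson's lemma, every subset of \(\ZZ_{\ge0}^k\) has finitely many minimal elements for the product order. Hence there are models \(\YY_1,\dots,\YY_s\) such that for every model \(\YY\) some \(j\) satisfies \(\lambda_{\YY_j}\le\lambda_\YY\) on all of \(\Pi\). The rational polyhedral cones
\[
 \Pi_j=\{x\in\Pi:\ \lambda_{\YY_j}(x)\le\lambda_{\YY_i}(x)\text{ for }i=1,\dots,s\}
\]
cover \(\Pi\). On \(\Pi_j\) the form \(\lambda_{\YY_j}\) is the smallest of all the \(\lambda_\YY\). Lemma~\ref{lem:degree}(1) now gives, for every model \(\YY\),
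\begin{equation}\label{eq:agree}
 w_{\YY_j}(x)=w_\YY(x)\qquad\text{for all }x\in\Pi_j\cap N_\YY .
\end{equation}

\smallskip\noindent\emph{Step 2. A cone on the central fiber.}
Let \(J\) be the set of those \(j\) for which \(\Pi_j\) meets \(\Mov^\circ(X)\). For \(j\in J\) this intersection is dense in \(\Pi_j\). By Lemma~\ref{lem:cover} and \eqref{eq:agree}, the map \(w_{\YY_j}\) sends it into \(\Mov(X_0)\). Thus
\[
 \Pi_0=\sum_{j\in J}w_{\YY_j}(\Pi_j)
\]
is a rational polyhedral cone contained in \(\Mov(X_0)\).

\smallskip\noindent\emph{Step 3. Its translates cover the interior.}
Let \(y\in\Mov^\circ(X_0)\). It is nef on a small modification of \(X_0\). Lemma~\ref{lem:lift}, applied to \(\XX\), gives a model \(\alpha:\XX\dashrightarrow\YY\) with \(y\in N_\YY\) and \(w_\YY(y)=y\). By \eqref{eq:movinclusion} we also have \(y\in\Mov^\circ(X)\). Choose \(\gamma\in\Bir(X)\) and \(j\in J\) with \(\gamma_*y\in\Pi_j\).

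After a base change, the map \(\alpha\circ\gamma^{-1}\) makes the same variety \(\YY\) into another model \(\YY^\gamma\). By construction,
\[
 N_{\YY^\gamma}=\gamma_*N_\YY,\qquad
 w_{\YY^\gamma}\circ\gamma_*=\gamma_{0*}\circ w_\YY .
\]
Applying \eqref{eq:agree} to \(\YY^\gamma\) and \(\gamma_*y\), we find
\[
 \gamma_{0*}y=w_{\YY^\gamma}(\gamma_*y)=w_{\YY_j}(\gamma_*y)\in\Pi_0 .
\]
So the \(\Bir(X_0)\)-translates of \(\Pi_0\) cover \(\Mov^\circ(X_0)\), and Lemma~\ref{lem:looijenga} applies.
\end{proof}

\section{Propagation from one fiber}\label{sec:propagation}

\subsection{Minimal central fibers}

\begin{theorem}\label{thm:up}
In the setting of Section~\ref{sec:specialization}, if \(X_0\) satisfies the movable cone conjecture, then so does \(X\).
\end{theorem}

\begin{proof}
Let \(\Pi_0\subset\Mov(X_0)\) be a rational polyhedral fundamental domain. By \eqref{eq:movinclusion}, the cone \(u(\Pi_0)\) lies in \(\Mov(X)\) for every \(u\in\UU(X_0)\). We claim that these cones cover \(\Mov^\circ(X)\).

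Given \(x\in\Mov^\circ(X)\), choose a model \(\YY\) with \(x\in N_\YY^+\). Then \(w_\YY(x)\in\Mov^+(X_0)\), so \(\delta_*w_\YY(x)\in\Pi_0\) for some \(\delta\in\Bir(X_0)\). Apply Lemma~\ref{lem:lift} to the small modification
\[
 Y_0\dashrightarrow X_0\overset{\delta}{\dashrightarrow}X_0 .
\]
It gives a model \(\YY'\) and an identification \(Y'_0\simeq X_0\) with \(r_{\YY'}=\delta_*\circ w_\YY\). The element \(u=r_{\YY'}^{-1}\) of \(\UU(X_0)\) satisfies \(x\in u(\Pi_0)\), as claimed.

By Proposition~\ref{prop:markings}, all the cones \(u(\Pi_0)\) are \(\Bir(X)\)-translates of finitely many of them. Lemma~\ref{lem:looijenga} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:global}
In a family as in Theorem~\ref{thm:A}, the movable cone conjecture holds either for all fibers or for none.
\end{theorem}

\begin{proof}
Consider first case~(2). Any two closed points of \(B\) are joined by a chain of irreducible curves. Pulling back to their normalizations, we may assume that \(B\) is a smooth curve. The geometric generic fiber \(X\) is minimal because the very general fiber is. For every closed point \(b\), Theorems~\ref{thm:down} and~\ref{thm:up} show that the conjecture for \(X_b\) is equivalent to the conjecture for \(X\).

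In case~(1), fix \(b\in B\). Since \(H^2(X_b,\OO)=0\), an ample line bundle on \(X_b\) extends over a connected neighborhood of \(b\). After shrinking, a power of it embeds the family in a projective space. The fibers over this neighborhood then belong to one connected component of the open subscheme of the Hilbert scheme parametrizing Calabi--Yau manifolds. By case~(2), the validity of the conjecture is locally constant on \(B\).
\end{proof}

\subsection{Canonical central fibers}
We now return to the setting of Section~\ref{sec:models}, where \(X_0\) need not be minimal.

\begin{theorem}\label{thm:transition}
If a \(\QQ\)-factorial terminalization \(\widehat X_0\) of \(X_0\) satisfies the strong cone conjecture, then so do \(X\) and the very general fiber of \(\pi\).
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:strong}(2), the Calabi--Yau varieties birational to \(\widehat X_0\) are represented by a finite list \(Z_1,\dots,Z_m\). Moreover there are rational polyhedral cones \(\Pi_i\) with \(\Aut(Z_i)\cdot\Pi_i=\Nef^+(Z_i)\).

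Let \(x\in\Mov^\circ(X)\), and choose a model \(\YY\) with \(x\in N^+_\YY\). By Lemma~\ref{lem:model}, \(Y_0\) is isomorphic to some \(Z_i\). We can choose the isomorphism so that it takes \(r_\YY(x)\) into \(\Pi_i\). Therefore
\[
 \Mov^\circ(X)\subset\bigcup_{i=1}^m\ \bigcup_{u\in\UU(Z_i)}u(\Pi_i).
\]
By \eqref{eq:nefinclusion}, each \(u(\Pi_i)\) lies in the nef cone of a small modification of \(X\). By Proposition~\ref{prop:markings}, these cones are \(\Bir(X)\)-translates of finitely many of them. Lemma~\ref{lem:strong}(1) gives the strong cone conjecture for \(X\), and hence for the very general fiber.
\end{proof}

\section{Hypersurfaces in products}\label{sec:examples}

A \emph{Schoen threefold} is a smooth fiber product \(W_1\times_{\PP^1}W_2\) of two relatively minimal rational elliptic surfaces with section. Suppose that the generic fibers of \(W_1\) and \(W_2\) are not isogenous. Gachet, Lin, Stenger and Wang proved that the threefold then has finitely many small modifications up to isomorphism, and that each satisfies the nef cone conjecture \cite[Theorem~1.6]{GLSW}. They use effective nef cones, and our version follows by Lemma~\ref{lem:looijenga}. Theorems~\ref{thm:transition} and~\ref{thm:global} give the following.

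\begin{corollary}\label{cor:schoen}
Let \(Z\) be a Calabi--Yau variety birational to such a Schoen threefold. The movable cone conjecture holds for every Calabi--Yau manifold deformation equivalent to a projective smoothing of \(Z\).\qed
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
The smooth hypersurfaces in~(1) form a connected family of Calabi--Yau manifolds. The general one satisfies the movable cone conjecture by \cite{CO}, so Theorem~\ref{thm:global} applies.

For~(2), let \(S_1\) and \(S_2\) be del Pezzo surfaces of degrees \(d_1,d_2\ge2\). Their anticanonical systems are free. Choose general sections \(f_i,g_i\in H^0(S_i,-K_{S_i})\). Blowing up the \(d_i\) base points of the pencil they span gives a relatively minimal rational elliptic surface \(W_i\to\PP^1\) with section. By generality, the singular fibers of \(W_1\) and \(W_2\) lie over disjoint subsets of \(\PP^1\). Hence
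\[
 \widehat Z=W_1\times_{\PP^1}W_2
 =\{sf_1+tg_1=sf_2+tg_2=0\}\subset S_1\times S_2\times\PP^1
\]
is smooth. The two generic fibers have different places of bad reduction, so they are not isogenous.

The image of \(\widehat Z\) in \(S_1\times S_2\) is the anticanonical hypersurface
\[
 Z=\{f_1g_2-g_1f_2=0\}.
\]
The projection \(\widehat Z\to Z\) is an isomorphism except over the \(d_1d_2\) points where all four sections vanish. Over each of them the fiber is a line. Thus \(Z\) is normal with a small crepant resolution, and it is a Calabi--Yau variety. A general anticanonical pencil through \(Z\) is a smoothing of it. The smooth anticanonical hypersurfaces form a connected family, so Corollary~\ref{cor:schoen} applies to all of them.
\end{proof}

\begin{thebibliography}{GLSW}

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

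\bibitem[CO]{CO} S. Cantat and K. Oguiso, \emph{Birational automorphism groups and the movable cone theorem for Calabi--Yau manifolds of Wehler type via universal Coxeter groups}, Amer. J. Math. \textbf{137} (2015), 1013--1044.

\bibitem[CDK]{CDK} E. Cattani, P. Deligne and A. Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. \textbf{8} (1995), 483--506.

\bibitem[CLLZ]{CLLZ} S. R. Choi, X. Li, Z. Li and C. Zhou, \emph{On the Morrison--Kawamata dream space and its applications}, preprint, 2025.

\bibitem[dFH]{dFH} T. de Fernex and C. D. Hacon, \emph{Deformations of canonical pairs and Fano varieties}, J. Reine Angew. Math. \textbf{651} (2011), 97--126.

\bibitem[De]{Deligne} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[El]{Elkik} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978), 139--147.

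\bibitem[GLSW]{GLSW} C. Gachet, H.-Y. Lin, I. Stenger and L. Wang, \emph{The effective cone conjecture for Calabi--Yau pairs}, arXiv:2406.07307.

\bibitem[Kau]{Kaup} W. Kaup, \emph{Infinitesimale Transformationsgruppen komplexer R\"aume}, Math. Ann. \textbf{160} (1965), 72--92.

\bibitem[Ka97]{Kaw97} Y. Kawamata, \emph{On the cone of divisors of Calabi--Yau fiber spaces}, Internat. J. Math. \textbf{8} (1997), 665--687.

\bibitem[Ka08]{Kaw08} Y. Kawamata, \emph{Flops connect minimal models}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 419--423.

\bibitem[Kl]{Kleiman} S. L. Kleiman, \emph{The Picard scheme}, in Fundamental algebraic geometry, Math. Surveys Monogr. 123, Amer. Math. Soc., 2005, 235--321.

\bibitem[Ko]{KollarEff} J. Koll\'ar, \emph{Effective base point freeness}, Math. Ann. \textbf{296} (1993), 595--605.

\bibitem[KM92]{KMflips} J. Koll\'ar and S. Mori, \emph{Classification of three-dimensional flips}, J. Amer. Math. Soc. \textbf{5} (1992), 533--703.

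\bibitem[KM98]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. 134, Cambridge Univ. Press, 1998.

\bibitem[Li]{Li} M.-L. Li, \emph{Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, II}, arXiv:2611.35598.

\bibitem[Lo]{Looijenga} E. Looijenga, \emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. \textbf{150} (2014), 1939--1962.

\bibitem[Lu]{Lutz} W. Lutz, \emph{The Morrison cone conjecture under deformation}, arXiv:2410.05949.

\bibitem[Mo93]{Mor93} D. R. Morrison, \emph{Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque \textbf{218} (1993), 243--271.

\bibitem[Mo96]{Mor96} D. R. Morrison, \emph{Beyond the K\"ahler cone}, Israel Math. Conf. Proc. \textbf{9} (1996), 361--376.

\bibitem[Se1]{Ser1} D. Serebrennikov, \emph{Constructibility aspects of the cone conjecture}, arXiv:2604.27303.

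\bibitem[Se2]{Ser2} D. Serebrennikov, \emph{Constructible properties of minimal models}, arXiv:2611.25693.

\bibitem[Sz]{Szendroi} B. Szendr\H{o}i, \emph{Some finiteness results for Calabi--Yau threefolds}, J. London Math. Soc. (2) \textbf{60} (1999), 689--699.

\bibitem[Vi]{Vial} C. Vial, \emph{Algebraic cycles and fibrations}, Doc. Math. \textbf{18} (2013), 1521--1553.

\bibitem[Wi]{Wilson} P. M. H. Wilson, \emph{The K\"ahler cone on Calabi--Yau threefolds}, Invent. Math. \textbf{107} (1992), 561--583; erratum, \textbf{114} (1993), 231--233.

\bibitem[Ya]{Yanez} J. I. Y\'a\~nez, \emph{Birational automorphism groups and the movable cone theorem for Calabi--Yau complete intersections of products of projective spaces}, J. Pure Appl. Algebra \textbf{226} (2022).

\end{thebibliography}

\end{document}
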